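\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{Corollary}[main]{Corollary}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\ox}{\otimes}
\newcommand{\Mg}{\mathcal{M}_K}
\newcommand{\Ms}{\mathcal{M}_k}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tors}{tors}
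\DeclareMathOperator{\Tor}{Tor}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Rational spheres and ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed, simply connected manifold is elliptic if the Betti numbers of its loop space grow at most polynomially over every field. Conjecturally, non-negative curvature implies ellipticity. We show that, up to an error bounded in terms of the dimension and the Betti numbers, each group $H^j$, $0<j<n$, of an elliptic rational homology $n$-sphere is cyclic, and vanishes unless $\gcd(j,n+1)$ is even and at least four. For $n \geq 5$, every bound on the Betti numbers leaves only finitely many such manifolds precisely when $n$ is even or $(n+1)/2$ is prime. We also bound the torsion in $\pi_2$ of elliptic manifolds, and all the torsion in their homology when the Euler characteristic is positive.
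\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, simply connected $n$-manifold with non-negative sectional curvature. Gromov's Betti number theorem \cite{Gromov} bounds the number of generators of $H_*(M;\Z)$ in terms of $n$, but it says nothing about their orders. The problem of controlling these orders appears in its purest form for \emph{rational homology spheres}, by which we mean closed, simply connected, smooth manifolds with $H^*(M;\Q) \cong H^*(\sph^n;\Q)$.

Two-sided bounds on the curvature and an upper bound on the diameter leave only finitely many such manifolds in each dimension \cite{FR, PT}. Without the upper curvature bound, the picture depends on the parity of $n$. In dimension seven, every finite cyclic group occurs as $H^4$ of a non-negatively curved example \cite{GKS, GZ}. In even dimensions, all known examples are homeomorphic to spheres. This is so for biquotients \cite{KZ}, and also for the positively curved examples recently found by Galaz-Garc\'ia \cite{GG}, following He, Liu and Yau \cite{HLY}, which are exotic spheres.

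An explanation was proposed by DeVito and Kerin \cite{DK}. They proved that an even-dimensional rational homology sphere which is a union of two disk bundles is homeomorphic to a sphere, and that a highly connected, odd-dimensional one has cyclic middle cohomology. The link to curvature is Grove's Double Soul Conjecture \cite{Grove}, according to which such a decomposition should always exist. However, the existence of a decomposition was left open in \cite{DGGK} even for the Lie groups $\mathrm{E}_7$ and $\mathrm{E}_8$.

The purpose of this article is to derive both phenomena, up to a bounded error, from the other principal conjecture in the subject. A closed, simply connected manifold $M$ is \emph{elliptic} if $\dim H_j(\Omega M;\F)$ grows at most polynomially in $j$ for every field $\F$. All simply connected biquotients and cohomogeneity-one manifolds are elliptic (see \cite{GH2} for the latter). The \emph{Bott--Grove--Halperin Conjecture}, in its strong form, asserts that every closed, simply connected manifold of non-negative, or even almost non-negative, curvature is elliptic; see \cite{GH1, Grove, GWY} for its various formulations.

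Much less than ellipticity will be needed. With $p$ ranging over the primes, define
$$
b(M) = \max_p \sum_j \dim H_j(M;\F_p)
$$
and
$$
\lambda(M) = \sup_p \, \limsup_{j \to \infty} \Big( \sum_{l \leq j} \dim H_l(\Omega M;\F_p) \Big)^{1/j} .
$$
Elliptic manifolds have $\lambda(M) = 1$. The main result describes the cohomology of a rational homology sphere of any dimension and any connectivity, provided that $\lambda(M)$ is close to $1$.

\begin{main}
\label{thm:A}
For all $n \geq 5$ and $b$, there exist $N \in \N$ and $\varepsilon > 0$ such that every rational homology sphere $M^n$ with $b(M) \leq b$ and $\lambda(M) \leq 1 + \varepsilon$ has the following properties.
\begin{enumerate}
\item For $0<j<n$, the group $N \cdot H^j(M;\Z)$ is cyclic.
\item For $0<j<n$, the group $N \cdot H^j(M;\Z)$ is trivial unless $\gcd(j,n+1)$ is even and at least $4$. In particular, it is always trivial if $n$ is even.
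\item If the prime $p$ does not divide $N$, then the Poincar\'e polynomial of $H^*(M;\F_p)$ is either $1+t^n$ or
\begin{equation}
\label{E:lens}
(1+t^{d-1})(1 + t^d + t^{2d} + \dots + t^{n+1-d})
\end{equation}
for some even, proper divisor $d \geq 4$ of $n+1$.
\end{enumerate}
\end{main}

Thus, large torsion is arranged as in a lens space, with the generator of degree two replaced by one of degree $d$. The error $N$ cannot be dispensed with, since the Wu manifold $\SU(3)/\SO(3)$ is elliptic and has $H^3 = \Z_2$. On the other hand, every pattern allowed by Theorem \ref{thm:A}(c) occurs. This determines exactly the dimensions in which there is a finiteness theorem.

\begin{main}
\label{thm:B}
Let $n \geq 5$. If $n$ is even or $(n+1)/2$ is prime, then for each $b$ there are only finitely many diffeomorphism types of rational homology spheres $M^n$ with $b(M) \leq b$ and $\lambda(M) = 1$. In every other dimension, there are infinitely many homotopy types of elliptic rational homology spheres with $b(M) \leq (n+1)/2$.
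\end{main}

The even-dimensional case is an instance of a result about all elliptic manifolds. Write $\tors G$ for the torsion subgroup of an abelian group $G$.

\begin{main}
\label{thm:C}
For all $n \geq 5$ and $b$, there exist $C$ and $\varepsilon > 0$ such that every closed, simply connected manifold $M^n$ with $b(M) \leq b$ and $\lambda(M) \leq 1 + \varepsilon$ satisfies
\begin{enumerate}
\item $|\tors \pi_2(M)| \leq C$;
\item $|\tors H_*(M;\Z)| \leq C$, provided that $\chi(M) > 0$.
\end{enumerate}
\end{main}

The $\sph^3$-bundles over $\sph^4$ show that (a) fails for $\pi_3$, and that (b) fails when $\chi(M) = 0$. The symmetric space $\mathrm{G}_2/\SO(4)$ shows that the torsion in (b) need not vanish.

Since a lower curvature bound and an upper diameter bound control $b(M)$, these theorems have the following geometric consequences.

\begin{Corollary}
\label{cor:D}
Let $n \geq 5$ and $D > 0$.
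\begin{enumerate}
\item If $n$ is even or $(n+1)/2$ is prime, then only finitely many elliptic rational homology $n$-spheres admit a metric with $\sec \geq -1$ and $\diam \leq D$. The same holds if ellipticity is replaced by the existence of some smooth metric whose geodesic flow has zero topological entropy.
\item If the Bott--Grove--Halperin Conjecture holds in dimension $n$, then the conclusions of Theorems \ref{thm:A} and \ref{thm:C} hold under non-negative curvature alone, with constants depending only on $n$. In particular, if $n$ is even, then only finitely many rational homology $n$-spheres admit non-negative curvature.
\end{enumerate}
\end{Corollary}

The limits of these results should be made clear. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} and Corollary \ref{cor:D}(a) are unconditional, but finiteness under a curvature hypothesis alone is obtained only conditionally. The constants are not effective, and the arguments do not decide whether an even-dimensional, elliptic rational homology sphere can have some torsion of small order. Hence, the exact conclusions which DeVito and Kerin obtain for double disk bundles are not recovered.

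The rational theory used below is due to Halperin \cite{Hal1} and F\'elix and Halperin \cite{FH}. In particular, the model for Theorem \ref{thm:C}(b) is Halperin's theorem that a rationally elliptic space with $\chi > 0$ has no rational cohomology in odd degrees. For primes which are large compared with the dimension, the work of Anick \cite{Anick} and Halperin \cite{Hal2} makes similar methods available modulo $p$; see \cite{FHT2} for elliptic spaces in this range, and \cite{MW} for a fixed space at almost all primes. Those methods do not apply to torsion such as $\Z_{2^r}$ with $r$ large, which must also be controlled in any finiteness theorem.

\

The idea of the proofs is that torsion of large order, at any prime, behaves like rational homology in a limit. Given a sequence of counterexamples, the structure constants of their Adams--Hilton models are assembled into a single model over a discrete valuation ring containing $\Q$. Its generic fiber records the rational homology of the manifolds, while its special fiber also sees the torsion whose order tends to infinity. A Noetherian argument, of the kind used to pass between characteristics in algebraic geometry, shows that the special fiber inherits slow growth from the mod-$p$ homology of the loop spaces, in all degrees at once. By a theorem of Anick, the model comes from a differential graded Lie algebra, so that the rational theory applies. For an odd-dimensional rational homology sphere, a comparison of the two fibers then determines the Betti numbers of the special one.

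Section \ref{S:basic} recalls the necessary algebra and constructs the limit. Theorem \ref{thm:C} is proved in Section \ref{S:even} and Theorem \ref{thm:A} in Section \ref{S:odd}. Section \ref{S:finite} contains the proofs of Theorem \ref{thm:B} and Corollary \ref{cor:D}.

\section{Basic structure}
\label{S:basic}

Throughout, $n \geq 5$, and homology and cohomology of spaces have integral coefficients unless others are specified. The abbreviation dg stands for differential graded.

\subsection{Cell structures and loop spaces}
\label{SS:cells}

Let $M$ be a closed, simply connected $n$-manifold. Decompose each group $H_j(M)$ into cyclic summands in such a way that the finite orders are its invariant factors. By \cite[Proposition 4C.1]{Hatcher}, $M$ is homotopy equivalent to a CW complex with the following cells:
\begin{itemize}
\item a \emph{generator} $j$-cell, which is a cellular cycle, for each summand of $H_j(M)$;
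\item a \emph{relator} $(j+1)$-cell $e$ for each finite summand of $H_j(M)$, with cellular boundary $m(e)\, e'$, where $e'$ is the corresponding generator cell and $m(e)$ is the order of the summand.
\end{itemize}
The numbers $m(e)$ attached to the relator $j$-cells are, therefore, the invariant factors of $\tors H^j(M)$. There is one $0$-cell, there are no $1$-cells, and there are no cells above dimension $n$. Since $H_{n-1}(M) = 0$, the only $n$-cell is a generator.

The number of summands of $H_j(M)$ is $\max_p \dim (H_j(M) \ox \F_p) \leq b(M)$. Consequently, for given $n$ and a given bound on $b(M)$, there are only finitely many possibilities for the \emph{pattern} of cells, that is, for the numbers of generator and relator cells in each dimension.

Let $V$ be the graded free abelian group with a basis element of degree $j-1$ for each $j$-cell, $j \geq 2$. The Adams--Hilton model \cite{AH} is a differential $\partial$ on the tensor algebra $T(V)$ whose linear part $\partial_1 \colon V \to V$ is the cellular boundary, up to sign, and which satisfies
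\begin{equation}
\label{E:AH}
H_*(T(V) \ox \F, \partial) \cong H_*(\Omega M;\F)
\end{equation}
for every field $\F$.

Following Anick \cite{Anick}, a \emph{Hopf algebra up to homotopy} over a commutative ring $R$ is a free, connected dg algebra $A$ over $R$, together with a morphism $\psi \colon A \to A \ox A$ which satisfies the axioms of a cocommutative coalgebra up to homotopy. A homotopy between morphisms $f$ and $g$ is an $(f,g)$-derivation $h$ of degree one with $f - g = \partial h + h \partial$.

\begin{theorem}[Anick {\cite[Section 8 and Theorem 4.8]{Anick}}]
\label{T:Anick}
The Adams--Hilton model of a simply connected CW complex is a Hopf algebra up to homotopy over $\Z$. If $R$ is a commutative ring containing $\Q$, then every finitely generated Hopf algebra up to homotopy over $R$ is isomorphic, as a dg algebra, to the universal enveloping algebra $U\LL$ of a free dg Lie algebra $\LL$ over $R$.
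\end{theorem}

\subsection{Elliptic algebras}

Let $\F$ be a field of characteristic zero. Let $\LL$ be a free dg Lie algebra over $\F$ on a finite-dimensional, positively graded vector space $E$, and let $\partial_1$ be the linear part of its differential. The minimal model of the Chevalley--Eilenberg cochains of $\LL$ is a simply connected, minimal Sullivan algebra $(\Lambda W, \delta)$ which satisfies, for $j>0$,
\begin{equation}
\label{E:dictionary}
\dim W^j = \dim H_{j-1}(\LL), \qquad \dim H^j(\Lambda W, \delta) = \dim H_{j-1}(E, \partial_1).
\end{equation}
Moreover, $H_*(U\LL) \cong U H_*(\LL)$ contains $H_*(\LL)$. For these facts, see \cite[Sections 21--23]{FHT}.

The algebra $(\Lambda W, \delta)$ is \emph{elliptic} if both $W$ and $H^*(\Lambda W,\delta)$ are finite dimensional. Its \emph{formal dimension} is the top degree of its cohomology. The \emph{associated pure differential} $\delta_\sigma$ vanishes on $W^{\mathrm{even}}$, and on $W^{\mathrm{odd}}$ it is the component of $\delta$ in $\Lambda W^{\mathrm{even}}$. The following results hold over any field of characteristic zero; a textbook account is in \cite[Sections 32 and 33]{FHT}.

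\begin{theorem}[F\'elix--Halperin \cite{FH}, Halperin \cite{Hal1}]
\label{T:elliptic}
Let $(\Lambda W,\delta)$ be as above. Then either $(\Lambda W,\delta)$ is elliptic, or $\sum_{l \leq j} \dim W^l$ grows exponentially in $j$. In the elliptic case, the following hold.
\begin{enumerate}
\item If $W$ has a basis consisting of elements $x_a$ of odd degree and $y_c$ of even degree, then the formal dimension is $\sum_a |x_a| - \sum_c (|y_c| - 1)$.
\item If $H^*(\Lambda W,\delta)$ has positive Euler characteristic, then it vanishes in odd degrees.
\item The algebra $H^*(\Lambda W,\delta_\sigma)$ is finite dimensional, and there is a multiplicative spectral sequence from $H^*(\Lambda W,\delta_\sigma)$ to $H^*(\Lambda W,\delta)$.
\end{enumerate}
\end{theorem}

\subsection{A limit in characteristic zero}

Consider closed, simply connected $n$-manifolds $M_i$, $i \in \N$, with the same pattern of cells and with $\lambda(M_i) \to 1$. Identify their cells, compatibly with the pairing $e \mapsto e'$, and write $m_i(e)$ for the order attached to the relator cell $e$ of $M_i$. Let $q_i$ be powers of primes $p_i$, with $q_i \to \infty$. The primes themselves may or may not be bounded.

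Call a relator cell $e$ \emph{large} if $q_i$ divides $m_i(e)$ for all $i$, and \emph{small} if $p_i$ does not divide $m_i(e)$ for any $i$. A relator cell may be neither. The sequence $(M_i,q_i)$ will be called \emph{degenerating} if some relator cell is large.

\begin{proposition}
\label{P:limit}
Let $(M_i,q_i)$ be a degenerating sequence. There exist a discrete valuation ring $\OO \supseteq \Q$, with residue field $k$, and a free dg Lie algebra $\LL$ over $\OO$ with the following properties.
\begin{enumerate}
\item The complex of indecomposables of $\LL$ is isomorphic to $V \ox \OO$, with the differential which vanishes on generator cells and sends a relator cell $e$ to $\pm\mu(e)\, e'$, for certain non-zero elements $\mu(e) \in \OO$.
\item The element $\mu(e)$ is a unit if $e$ is small, and is not a unit if $e$ is large.
\item The vector space $H_*(\LL \ox_\OO k)$ is finite dimensional.
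\end{enumerate}
\end{proposition}

\begin{proof}
The Adams--Hilton models $A_i$ of the $M_i$ all have the same underlying algebra $T(V)$. The differential, the diagonal and the homotopies which make $A_i$ a Hopf algebra up to homotopy are determined by their values on the finite basis of $V$. These values lie in fixed homogeneous components of $T(V)^{\ox r}$, $r \leq 3$, which are free abelian of finite rank. Hence, the whole structure is given by a vector of integers whose length is independent of $i$, and the axioms are polynomial identities in its entries which are also independent of $i$.

Regard each entry as an element of the ring $\prod_i \Z$, and let $S$ be the subring which these finitely many elements generate. Then $S$ is Noetherian, and the same identities hold in $S$. Thus, there is a Hopf algebra up to homotopy $A = T(V) \ox S$ over $S$, whose base change along the $i$-th projection $S \to \Z$ is $A_i$. The sequences $\mathbf{m}(e) = (m_i(e))_i$ belong to $S$, since they are, up to sign, coefficients of the differential.

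Let $R = \prod_i \Z/q_i\Z$ and let $\rho \colon S \to R$ be the reduction map. Since $q_i \to \infty$, no non-zero integer vanishes in $R$. Therefore, $R \ox \Q \neq 0$, and there is a ring homomorphism $\varphi$ from $R$ to a field of characteristic zero. Define
$$
\pp = \ker(\varphi \circ \rho).
$$
This is a prime ideal of $S$ with $\pp \cap \Z = 0$. If $e$ is large, then $\rho(\mathbf{m}(e)) = 0$ and so $\mathbf{m}(e) \in \pp$. If $e$ is small, then $\rho(\mathbf{m}(e))$ is a unit and so $\mathbf{m}(e) \notin \pp$.

The key observation is that
\begin{equation}
\label{E:key}
\text{for infinitely many $i$, the $i$-th projection $S \to \F_{p_i}$ vanishes on $\pp$.}
\end{equation}
To see this, choose generators $f_1, \dots, f_r$ of $\pp$, and suppose that the projection is non-zero on $\pp$ for all $i > i_0$. For each such $i$, the $i$-th coordinate of some $f_a$ is then a unit in $\Z/q_i\Z$. Hence, there are $g_a \in R$ such that $u = \sum_a g_a\, \rho(f_a)$ has $i$-th coordinate $1$ for all $i > i_0$. The element $1-u$ is annihilated by the integer $q_1 \cdots q_{i_0}$, which gives $\varphi(u) = 1$. This is absurd, because $\varphi(\rho(f_a)) = 0$ for all $a$.

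Let $\kappa$ be the fraction field of $S/\pp$, and let $i$ be as in \eqref{E:key}. In each degree, the differential of $A$ is a finite matrix over $S$. Any minor of this matrix which vanishes in $\kappa$ lies in $\pp$, and hence vanishes in $\F_{p_i}$. The rank over $\F_{p_i}$ is, therefore, at most the rank over $\kappa$. By \eqref{E:AH}, it follows that
\begin{equation}
\label{E:semicontinuity}
\dim H_j(A \ox_S \kappa) \leq \dim H_j(\Omega M_i;\F_{p_i}) \quad \text{for all } j.
\end{equation}
Since this holds for infinitely many $i$, and $\lambda(M_i) \to 1$, the homology of $A \ox_S \kappa$ grows subexponentially.

Now choose a minimal prime $\pp_0$ of $S$ contained in $\pp$. The elements $\mathbf{m}(e)$ have no zero coordinates, so they are not zero divisors in $S$. As a minimal prime consists of zero divisors, none of them lies in $\pp_0$. In particular, $\pp_0 \neq \pp$, because some cell is large. The localization $(S/\pp_0)_\pp$ is thus a Noetherian local domain which contains $\Q$ and is not a field. Such a ring is dominated by a discrete valuation ring $\OO$ with the same fraction field \cite[Tag 00PH]{Stacks}. The residue field $k$ of $\OO$ is an extension of $\kappa$.

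By Theorem \ref{T:Anick}, there is an isomorphism $A \ox_S \OO \cong U\LL$ of dg algebras, with $\LL$ a free dg Lie algebra over $\OO$. The indecomposables of $\LL$ are those of $U\LL$. Therefore, (a) and (b) hold if $\mu(e)$ is taken to be the image of $\mathbf{m}(e)$ in $\OO$. Finally, $H_*(\LL \ox_\OO k)$ is contained in $H_*(A \ox_S k)$ and so grows subexponentially. Hence, (c) follows from \eqref{E:dictionary} and the dichotomy in Theorem \ref{T:elliptic}.
\end{proof}

Let $K$ be the fraction field of $\OO$. The minimal Sullivan algebras $\Mg$ and $\Ms$ associated to $\LL \ox_\OO K$ and $\LL \ox_\OO k$ will be called the \emph{generic model} and the \emph{special model} of the sequence, respectively. Their cohomology can be read off from \eqref{E:dictionary} and Proposition \ref{P:limit}(a). The generic model has the rational Betti numbers of the manifolds $M_i$. In the special model,
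\begin{equation}
\label{E:extra}
\begin{gathered}
\text{each relator $j$-cell $e$ for which $\mu(e)$ is not a unit contributes}\\
\text{one further class in each of the degrees $j-1$ and $j$.}
\end{gathered}
\end{equation}
In particular, the cohomology of both models has Euler characteristic $\chi(M_i)$, and both have formal dimension $n$.

\begin{lemma}
\label{L:pairs}
Both models are elliptic, and $H_j(\LL)$ is torsion free for all odd $j$. The degrees of the generators of $\Ms$ are those of the generators of $\Mg$, together with finitely many pairs $(d_a - 1, d_a)$, where each $d_a$ is even and at least $4$.
\end{lemma}

\begin{proof}
In each degree, $\LL$ is a finitely generated, free $\OO$-module. Write $H_j(\LL)$ as the sum of a free module of rank $r_j$ and $t_j$ non-zero cyclic torsion modules. The universal coefficient theorem gives
$$
\dim H_j(\LL \ox_\OO K) = r_j, \qquad \dim H_j(\LL \ox_\OO k) = r_j + t_j + t_{j-1}.
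$$
By Proposition \ref{P:limit}(c), both models are elliptic. By \eqref{E:dictionary}, the generators of $\Ms$ are obtained from those of $\Mg$ by adding a pair in degrees $j+1$ and $j+2$ for each torsion summand of $H_j(\LL)$.

Consider the effect of such a pair on the formula in Theorem \ref{T:elliptic}(a). If $j$ is even, it contributes $(j+1) - (j+1) = 0$. If $j$ is odd, it contributes $(j+2) - j = 2$. As the two formal dimensions agree, it follows that $t_j = 0$ for all odd $j$. Since $\LL$ is positively graded, the remaining pairs have $j \geq 2$ even, as claimed.
\end{proof}

\section{Positive Euler characteristic}
\label{S:even}

Two kinds of degeneration can be excluded at once.

\begin{proposition}
\label{P:even}
In a degenerating sequence, $\chi(M_i) \leq 0$ and no relator $3$-cell is large.
\end{proposition}

\begin{proof}
By \eqref{E:extra}, a large cell gives cohomology classes of $\Ms$ in two consecutive degrees, one of which is odd. Since $\Ms$ is elliptic, Theorem \ref{T:elliptic}(b) shows that $\chi(M_i) \leq 0$.

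Elements of degree one in $\LL$ are cycles, and hence so are their brackets. It follows that $H_1(\LL)$ agrees with the first homology of the complex of indecomposables. If $e$ is a relator $3$-cell, then $\OO/(\mu(e))$ is a direct summand of this module. Since $\mu(e) \neq 0$ and $H_1(\LL)$ is torsion free, by Lemma \ref{L:pairs}, the element $\mu(e)$ is a unit. Therefore, $e$ is not large.
\end{proof}

The following remark converts statements about sequences into uniform bounds: if a positive integer does not divide $i!$, then it is divisible by a prime power greater than $i$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The groups in question have a bounded number of generators, so it is enough to bound their exponents.

If (a) were false, then for each $i$ there would be a manifold $M_i$ with $b(M_i) \leq b$ and $\lambda(M_i) \leq 1 + 1/i$, such that the exponent of $\tors \pi_2(M_i) \cong \tors H_2(M_i)$ does not divide $i!$. Some prime power $q_i > i$ would then divide the order attached to a relator $3$-cell of $M_i$. After passing to a subsequence on which the pattern and this cell are constant, one obtains a degenerating sequence with a large relator $3$-cell. This contradicts Proposition \ref{P:even}.

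In the same way, the failure of (b) would produce a degenerating sequence with $\chi(M_i) > 0$, which is also impossible.
\end{proof}

\section{Odd-dimensional rational homology spheres}
\label{S:odd}

In odd dimensions, degenerating sequences of rational homology spheres do exist. However, their special models are very restricted.

\begin{proposition}
\label{P:odd}
Let $(M_i,q_i)$ be a degenerating sequence of rational homology $n$-spheres. Then $n$ is odd, and the Poincar\'e polynomial of $H^*(\Ms)$ is given by \eqref{E:lens} for some even, proper divisor $d \geq 4$ of $n+1$.
\end{proposition}

\begin{proof}
If $n$ were even, then $\chi(M_i) = 2$, contradicting Proposition \ref{P:even}. Thus, $n$ is odd. The generic model has the cohomology of $\sph^n$, so it has a single generator, of degree $n$. By Lemma \ref{L:pairs},
$$
\Ms = \big(\Lambda(z, x_1, \dots, x_s, y_1, \dots, y_s), \delta \big),
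$$
where $|z| = n$, $|x_a| = d_a - 1$ and $|y_a| = d_a$, with even integers $4 \leq d_1 \leq \dots \leq d_s$. Since some cell is large, \eqref{E:extra} shows that $\dim H^*(\Ms) > 2$. Hence, $s \geq 1$. Set $d = d_1$.

Every generator has degree at least $\min(d-1,n)$. In fact, $d - 1 < n$, since otherwise $\Ms$ would have no generators, and hence no cohomology, in degrees $0<j<n$, contrary to \eqref{E:extra}. Thus, non-zero decomposable elements have degree at least $2(d-1) > d$. As $\delta x_1$ is decomposable of degree $d$, it follows that
$$
\delta x_1 = 0.
$$

The associated pure algebra is the Koszul complex over $P = k[y_1, \dots, y_s]$ on the elements
$$
\delta_\sigma x_1 = 0, \quad f_2 = \delta_\sigma x_2, \quad \dots, \quad f_s = \delta_\sigma x_s, \quad g = \delta_\sigma z.
$$
By Theorem \ref{T:elliptic}(c), its zeroth Koszul homology $B = P/(f_2, \dots, f_s, g)$ is finite dimensional. The $s$ homogeneous elements $f_2, \dots, f_s, g$ are, therefore, a system of parameters in a polynomial ring on $s$ variables, and so form a regular sequence. Consequently, the cohomology of the pure algebra is $\Lambda(x_1) \ox B$, and $B$ has Poincar\'e series
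$$
\frac{(1-t^{n+1}) \prod_{a=2}^s (1-t^{d_a})}{\prod_{a=1}^s (1-t^{d_a})} = \frac{1-t^{n+1}}{1-t^d}.
$$
Since this is a polynomial, $d$ divides $n+1$, and it is a proper divisor because $d-1<n$. Hence, $\Lambda(x_1) \ox B$ has the Poincar\'e polynomial \eqref{E:lens}.

It remains to show that the spectral sequence of Theorem \ref{T:elliptic}(c) collapses. The algebra $\Lambda(x_1) \ox B$ is concentrated in degrees congruent to $0$ or $-1$ modulo $d$, and $B$ is the part in degrees congruent to $0$. Since $d \geq 4$ and the differentials raise degree by one, they all vanish on $B$. They also vanish on $x_1$, which is a $\delta$-cocycle. By multiplicativity, they vanish identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Each assertion remains true if $N$ is replaced by a multiple and $\varepsilon$ is decreased, so the three may be proved separately. Suppose that one of them fails for $(N,\varepsilon) = (i!, 1/i)$ for every $i$, and let $M_i$ be a counterexample. After passing to a subsequence, it may be assumed that the pattern of cells is constant and, in cases (a) and (b), that the offending degree $j$ is constant.

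(a) Since $i! \cdot H^j(M_i)$ is not cyclic, the second largest invariant factor of $H^j(M_i)$ does not divide $i!$. Thus, some prime power $q_i > i$ divides both of the two largest invariant factors. This gives a degenerating sequence with two large relator $j$-cells, so that $\dim H^j(\Ms) \geq 2$ by \eqref{E:extra}. However, all coefficients of \eqref{E:lens} are at most one, which contradicts Proposition \ref{P:odd}.

(b) In this case one obtains a degenerating sequence with a large relator $j$-cell, where $\gcd(j,n+1)$ is not an even number $\geq 4$. By \eqref{E:extra}, both $H^{j-1}(\Ms)$ and $H^j(\Ms)$ are non-zero. By Proposition \ref{P:odd}, each of $j-1$ and $j$ is congruent to $0$ or $-1$ modulo an even divisor $d \geq 4$ of $n+1$. This forces $d$ to divide $j$ and, hence, to divide $\gcd(j,n+1)$, a contradiction.

(c) Here there are primes $p_i > i$ such that the Poincar\'e polynomial of $H^*(M_i;\F_{p_i})$ is not of the stated form. Take $q_i = p_i$ and pass to a subsequence on which every relator cell is either large or small. Some cell is large, since otherwise the polynomial would be $1+t^n$. By Proposition \ref{P:limit}(b), the element $\mu(e)$ vanishes in $k$ if and only if $m_i(e)$ vanishes in $\F_{p_i}$. Hence, $H^*(\Ms)$ and $H^*(M_i;\F_{p_i})$ have the same Poincar\'e polynomial, which contradicts Proposition \ref{P:odd}.
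\end{proof}

\section{Finiteness and examples}
\label{S:finite}

Observe that $n+1$ has an even, proper divisor $d \geq 4$ if and only if $n$ is odd and $(n+1)/2$ is composite. In all other dimensions, Theorem \ref{thm:A}(b) bounds the torsion. The passage from there to diffeomorphism types is standard, and is included for completeness.

\begin{lemma}
\label{L:finite}
There are only finitely many diffeomorphism types of rational homology $n$-spheres with given integral homology groups.
\end{lemma}

\begin{proof}
Let $M^\circ$ be the complement of an open disk in such a manifold $M$. Its reduced homology is finite. By the homology decomposition \cite[Theorem 4H.3]{Hatcher}, $M^\circ$ is built, up to homotopy, by successively attaching cones on Moore spaces which are determined by $H_*(M)$. Each stage is simply connected with finite reduced homology and so, by Serre's theorem, has finite homotopy groups. Thus, there are finitely many homotopy classes of attaching maps at each stage, and also for the top cell of $M$. This leaves finitely many homotopy types.

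Now fix $M$ and consider a homotopy equivalence $M' \to M$. The finitely generated abelian group $[M,G/O]$ is detected rationally by Pontryagin classes. The only rational Pontryagin class of $M$ or $M'$ which could be non-zero lies in degree $n$, and it vanishes by the signature theorem. The normal invariant of $M' \to M$ therefore lies in the finite group $\tors [M,G/O]$. By simply connected surgery \cite{Browder}, it determines $M'$ up to connected sum with an element of the finite group $bP_{n+1}$.
\end{proof}

The next proposition shows that Theorem \ref{thm:A}(c) is sharp. The examples are modelled on the description of lens spaces as skeleta of $K(\Z_p,1)$.

\begin{proposition}
\label{P:examples}
Let $n+1 = md$, where $d \geq 4$ is even and $m \geq 2$, and let $p > n$ be prime. Then there is an elliptic rational homology $n$-sphere $M$ with $b(M) = 2m$ whose cohomology in degrees $0<j<n$ is
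$$
H^j(M) \cong
\begin{cases}
\Z_p, & j \equiv 0 \mod d, \\
0, & \text{otherwise.}
\end{cases}
$$
\end{proposition}

\begin{proof}
Let $Z = K(\Z_p, d-1)$. Its reduced integral homology groups are finite $p$-groups. Since $p > n$, the algebra $H^*(Z;\F_p)$ agrees in degrees $\leq n+2$ with $\Lambda(x) \ox \F_p[y]$, where $|x| = d-1$ and $y = \beta x$ is the Bockstein of $x$. As $\beta(xy^{r-1}) = y^r$, the reduced integral homology in degrees $\leq n$ is $\Z_p$ in the degrees $rd-1$, $1 \leq r \leq m$, and is zero otherwise.

Give $Z$ a cell structure with generator and relator cells, as in Section \ref{SS:cells}, and let $Y$ be its $n$-skeleton. Then $Y$ is a finite, simply connected complex with $H_n(Y) \cong \Z$ and with the required cohomology in lower degrees. The cellular boundary maps vanish modulo $p$, so that
\begin{equation}
\label{E:ring}
H^*(Y;\F_p) \cong \Lambda(x) \ox \F_p[y]/(y^m).
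\end{equation}
Over every other prime field, $Y$ has the cohomology of $\sph^n$. Thus, cap product with a generator of $H_n(Y)$ is an isomorphism over every prime field and, hence, over $\Z$. In other words, $Y$ is a Poincar\'e complex.

The $(n-1)$-skeleton $Y'$ has no cells of dimension $n-1$, and its reduced homology consists of finite $p$-groups. The stable stems $\pi_r^s$ are finite of order prime to $p$ for $0 < r < 2p-3$. Therefore, the Atiyah--Hirzebruch spectral sequence gives $\pi_{n-1}^s(Y') = 0$, and the top cell of $Y$ splits off stably. Hence, the top homology class of the Thom space of a trivial vector bundle of large rank over $Y$ is spherical. Since $n \geq 7$ is odd, the Browder--Novikov theorem \cite{Browder} shows that $Y$ is homotopy equivalent to a closed, smooth manifold $M$. Clearly, $b(M) = 2m$.

By the Eilenberg--Moore spectral sequence, the Betti numbers of $\Omega M$ over a field $\F$ are bounded by those of $\Tor^{H^*(M;\F)}(\F,\F)$. By \eqref{E:ring}, the Poincar\'e series of the latter is
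$$
\frac{1+t^{d-1}}{(1-t^{d-2})(1-t^{n-1})}
$$
in characteristic $p$, while it is $1/(1-t^{n-1})$ in any other characteristic. Both series have coefficients of polynomial growth, so $M$ is elliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that $n$ is even or $(n+1)/2$ is prime. Then there is no $0<j<n$ for which $\gcd(j,n+1)$ is even and at least $4$. By Theorem \ref{thm:A}(b), the groups $H^j(M)$, $0<j<n$, are annihilated by $N$. They also have at most $b$ generators, so there are finitely many possibilities for them, and Lemma \ref{L:finite} applies.

In the remaining dimensions, apply Proposition \ref{P:examples} with $d$ fixed and $p$ varying. The resulting manifolds have distinct cohomology groups, and satisfy $b(M) = 2(n+1)/d \leq (n+1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
If $M^n$ admits a metric with $\sec \geq -1$ and $\diam \leq D$, then Gromov's theorem \cite{Gromov} bounds $b(M)$ in terms of $n$ and $D$. By rescaling, the bound depends only on $n$ if $M$ is non-negatively curved. If $M$ is elliptic, then $\lambda(M) = 1$ by definition. If $M$ admits a smooth metric of zero topological entropy, then the homology of $\Omega M$ grows subexponentially over every field, by the work of Gromov, Yomdin and Paternain (see \cite[Chapter 5]{Paternain}), and again $\lambda(M) = 1$. Both parts now follow from Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.
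\end{proof}

The same proof shows that Corollary \ref{cor:D}(b) holds for almost non-negative curvature if the conjecture does. In that setting, finiteness fails in every dimension $n = 4r-1 \geq 7$. Indeed, pulling back the unit tangent bundle of $\sph^{2r}$ by a map $\sph^{2r} \to \sph^{2r}$ of degree $l \geq 1$ gives a rational homology sphere with $H^{2r} \cong \Z_{2l}$, which has almost non-negative curvature by \cite{FY}. Thus, granted the conjecture, the finiteness question for almost non-negatively curved rational homology spheres of dimension $n \geq 5$ is settled, except when $(n+1)/2$ is odd and composite. The first such dimension is $17$.

\end{document}
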